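\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}[1]{\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The Spectrum of the Cut-and-Project PETs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice in $\R^{n+1}$ and a box in $\R^n$ determine a polytope exchange transformation (PET), namely the first return map of a linear toral flow to the box. For $n=1$ this is an exchange of at most three intervals, and it is never mixing.

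We show that for every $n\geq 2$ and almost every lattice, the PET has countable Lebesgue spectrum. The same holds for the first return map of almost every rotation of the $n$-torus to almost every parallelepiped. The proof is an induction on scales for the characteristic function of the number of lattice points in a randomly translated box.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about how random a map can be if it only cuts a polytope into finitely many pieces and translates them.

\begin{definition}
A \textit{polytope exchange transformation (PET)} of a polytope $W$ is a map $f:W\to W$ which is a translation on each piece of a finite partition into polytopes, and for which the images of the pieces again partition $W$.
\end{definition}

A PET preserves Lebesgue measure, so $h\mapsto h\circ f$ is a unitary operator on the space $L^2_0(W)$ of functions of mean zero.

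\begin{definition}
The map $f$ has \textit{countable Lebesgue spectrum} if $L^2_0(W)$ has an orthonormal basis of the form $\{h_j\circ f^m: j\geq 1,\ m\in\Z\}$. Equivalently, the maximal spectral type is Lebesgue measure and the multiplicity is infinite almost everywhere.
\end{definition}

This is the spectrum of a Bernoulli shift, and it implies mixing.

\subsection{Background}
In dimension one, PETs are interval exchanges. Katok \cite{K} proved that they are never mixing. Berk \cite{Be} recently proved that an exchange of three intervals never has a Lebesgue component in its spectrum.

In higher dimensions, PETs have zero entropy by a theorem of Buzzi \cite{Bu}. Most detailed information comes from renormalizable families with many periodic tiles, such as those of Hooper \cite{Ho}, Schwartz \cite{Sc} and Yi \cite{Y}. Yi singles out the dynamics of aperiodic orbits as the main gap in the theory, and asks about minimality, ergodicity and recurrent examples in dimension two or higher. Alevy, Kenyon and Yi \cite{AKY} then used cut-and-project sets to construct planar exchanges whose orbits are dense and equidistributed. We determine the spectrum of almost every such map of a rectangle, and of its analogue in every higher dimension.

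Lebesgue spectrum has been obtained from toral translations in two other ways. First, one may induce on a specially constructed measurable set. De la Rue \cite{R} showed that every ergodic system induces one with Lebesgue spectrum, and Abdedou, Fayad and Thouvenot \cite{AFT} obtained infinite multiplicity. Second, one may change time in a linear flow with specially chosen frequencies. This gives mixing \cite{F} and countable Lebesgue spectrum \cite{AFK}. In our theorem the set is a box and the frequencies are typical. We know of no published example of a PET with Lebesgue spectrum.

The number of visits of a typical orbit to a box differs from its mean by at most a power of a logarithm. See Skriganov \cite{Sk} for bounds of this kind, and Dolgopyat and Fayad \cite{DF} for a limit law. Like them, we work on the space of lattices. However, we need the distribution of this number modulo $1/t$, with an error which is a definite negative power of the time.

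\subsection{Cut-and-Project PETs}
Let $d=n+1$, let $\be_1,\dots,\be_d$ be the standard basis of $\R^d$, and let $\pi:\R^d\to\R^n$ forget the last coordinate. A \textit{box} is a product of intervals $(x,y]$. A lattice $\Lambda\subset\R^d$ is \textit{irrational} if no nonzero vector of $\Lambda$ or of its dual $\Lambda^*$ has last coordinate zero. Almost every unimodular lattice is irrational. For $n=2$ the next construction is that of \cite{AKY}.

\begin{definition}
Let $\Lambda$ be an irrational unimodular lattice and $W\subset\R^n$ a box. For $w\in W$, consider the vectors $\lambda\in\Lambda$ with $w+\pi(\lambda)\in W$ and $\lambda_d>0$. Choose the one with the smallest $\lambda_d$, and put
\[
f_{\Lambda,W}(w)=w+\pi(\lambda),\qquad r(w)=\lambda_d.
\]
We call $f_{\Lambda,W}$ a \textit{cut-and-project PET}.
\end{definition}

This is the first return map to $W\times\{0\}$ of the flow $\varphi_s(x)=x-s\be_d$ on $\R^d/\Lambda$, and $r$ is the return time. The flow is minimal and uniquely ergodic. Hence $r$ is bounded, finitely many $\lambda$ occur, and $f_{\Lambda,W}$ is an ergodic exchange of finitely many boxes.

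The family is closed under renormalization. The first return map to a smaller box $W'$ is $f_{\Lambda,W'}$, and a diagonal matrix of determinant one rescales $W'$ to a translate of $W$.

\subsection{Main Results}
\begin{theorem}[Lebesgue Spectrum]\label{main}
Let $n\geq2$ and let $W\subset\R^n$ be a box. For almost every unimodular lattice $\Lambda\subset\R^{n+1}$, the PET $f_{\Lambda,W}$ has countable Lebesgue spectrum. In particular, it is mixing.
\end{theorem}

By \cite{K}, the condition $n\geq 2$ is necessary. Since the theorem is about typical lattices, it does not decide the spectrum of the algebraic examples in \cite{AKY}.

\begin{corollary}\label{rot}
Let $n\geq2$. For almost every $\omega\in\R^n$, and almost every $A\in GL_n(\R)$ such that $P=A(0,1]^n$ injects into $\R^n/\Z^n$, the first return map of the rotation $x\mapsto x+\omega$ to $P$ has countable Lebesgue spectrum.
\end{corollary}

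Write $e(t)=\exp(2\pi i t)$. For $s\geq0$, let $N_s(x)$ be the number of points of $\Lambda+x$ in $W\times(0,s]$. For $s<0$, let it be minus the number of points in $W\times(s,0]$. Thus $N_s$ counts the returns of the flow up to time $s$. For $k\in\Lambda^*$ put
\[
\psi_s(k,t)=\int_{\R^d/\Lambda}e\big(tN_s(x)+k\cdot x\big)\,dx .
\]
Most of our work goes into the following estimate.

\begin{theorem}[Decay]\label{decay}
For each $n\geq2$ there is $c>0$ with the following property. For every box $W$, almost every $\Lambda$, every $k\in\Lambda^*$ and every compact $K\subset(0,1)$,
\[
\Sigma_K(k):=\int_0^\infty(1+s)^c\sup_{t\in K}|\psi_s(k,t)|^2\,ds<\infty .
\]
\end{theorem}

\subsection{Outline}
Section 2 collects elementary facts on random lattices.

In Section 3, we attach a function to each face of a box and show how to decouple these functions.

Section 4 proves the Decay Theorem by two base cases and two inductions.

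In Section 5, we deduce Theorem \ref{main} and Corollary \ref{rot}.

The exponents used in the inductions are checked in Section 6.

\section{Preliminaries}
Throughout, $d=n+1\geq3$. We fix an interval $K=[t_0,1-t_0]$ with $0<t_0\leq1/4$, and all estimates are uniform in $t\in K$. We write $\avg$ for a normalized integral and $\lesssim$ for an inequality up to a constant factor. Tori carry their probability Haar measure.

\subsection{Random Lattices}
Let $X_V$ be the space of lattices in $\R^d$ of covolume $1/V$, with its $SL_d(\R)$-invariant probability measure. We think of $V$ as large. A linear map of determinant $D>0$ carries the measure on $X_V$ to the measure on $X_{V/D}$. Siegel's formula \cite{Si} states that
\[
\E\sum_{\lambda\in\Lambda\setminus0}F(\lambda)=V\int_{\R^d}F\qquad\text{for measurable }F\geq0 .
\]

\begin{definition}
An event depending on $V$ is \textit{likely} if it fails with probability $O(V^{-\delta})$ for some $\delta>0$.
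\begin{enumerate}
\item We write $F\prec G$ if, for every $\epsilon>0$, the event $F\leq V^\epsilon G$ is likely.
\item For $F\geq0$ and a nonrandom $\mu$, we write $\E^*F\prec\mu$ if, for every $\epsilon>0$, there is a likely event $\cG$ with $\E[1_\cG F]\lesssim V^\epsilon\mu$.
\end{enumerate}
A family of such bounds holds \textit{simultaneously} if, for each $\epsilon$, one likely event serves for the whole family. The events may always depend on $t$.
\end{definition}

The notation is adapted from stochastic domination in random matrix theory. The relation $\prec$ is transitive and respects sums and products. An intersection of $(\log V)^{O(1)}$ uniformly likely events is likely. Markov's inequality gives two more rules. First, $\E^*F\prec\mu$ implies $F\prec\mu$. Second, if $\cG$ is likely and $g_s\in SL_d(\R)$ depends on a parameter $s$ in a probability space, then
\begin{equation}\label{half}
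\{\Lambda: g_s\Lambda\in\cG\text{ for at least half of all }s\}\quad\text{is likely.}
\end{equation}

\subsection{Lattice Points in Boxes}
\begin{lemma}\label{count}
Let $D$ be a box, which may depend on $V$.
\begin{enumerate}
\item If $V|D|\lesssim1$, then $\sup_x\#((\Lambda+x)\cap D)\prec1$.
\item If $V|D|\gtrsim1$, then $\avg_DF\prec\int_{\R^d/\Lambda}F$, simultaneously for all $F\geq0$ on $\R^d/\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The supremum in (1) is at most $Z=\#(\Lambda\cap(D-D))$, and $\E Z=1+2^dV|D|$. The projection of $D$ to the torus is at most $Z$-to-one, so $\avg_DF\leq Z(V|D|)^{-1}\int F$.
\end{proof}

\begin{lemma}\label{disc}
Let $\Delta(\Lambda)$ be the supremum of $\big|\#(\Lambda\cap B)-V|B|\big|$ over all boxes $B$ with sides at most $2$. Then $\Delta\prec1$.
\end{lemma}
\begin{proof}
Enlarge or shrink $B$ by $1/V$ on each side, and convolve its indicator with a smooth product bump of width $1/V$. This gives a majorant and a minorant of $1_B$ whose integrals are $|B|+O(1/V)$. Poisson summation gives
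\[
\Delta\lesssim1+V\sum_{k\in\Lambda^*\setminus0}\ \prod_{r=1}^d(1+|k_r|)^{-1}(1+|k_r|/V)^{-1}.
\]
The dual is a random lattice in $X_{1/V}$. So the right side has mean $O(\log^dV)$.
\end{proof}

\subsection{A Norm on an Interval}
Let $0<\alpha<1$. We will choose $\alpha$ afresh at each of the finitely many induction steps, and constants may depend on it. For an interval $I$, let $\kappa_I$ be the probability measure on $I\times I$ with density proportional to $|u-u'|^{-\alpha}$. For bounded $h$ put
\[
\|h\|_I^2=\int h(u')\overline{h(u)}\,d\kappa_I(u,u').
\]
This norm controls the average of $h$. Unlike the average, it is stable under cutoffs.

\begin{lemma}\label{norm}
For every interval $J\subset I$, we have $\|1_Jh\|_I\lesssim\|h\|_I$ and $\big|\int_Jh\big|\lesssim|I|\,\|h\|_I$.
\end{lemma}
\begin{proof}
Take $I=(0,1]$ and extend $h$ by zero. Then $\|h\|_I^2$ is a positive multiple of $\int|\hat h(\xi)|^2|\xi|^{\alpha-1}d\xi$. Multiplication by $1_J$ acts on $\hat h$ as a combination of two modulated Hilbert transforms. The Hilbert transform is bounded on $L^2(|\xi|^b\,d\xi)$ for $-1<b<1$, see \cite{HMW}. This gives the first bound. For the second, pair $1_Jh$ with a fixed smooth compactly supported function equal to $1$ on $I$, and apply Plancherel and Cauchy--Schwarz.
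\end{proof}

\section{The Bundle of Pairs}
Let $Y_V$ be the space of pairs $z=(L,L')=(\Lambda+x,\Lambda+x')$ with $\Lambda\in X_V$. It is a fiber bundle over $X_V$ with fiber $(\R^d/\Lambda)^2$, and its natural probability measure is $SL_d(\R)$-invariant. For a function $g$ on $Y_V$, let $\fa g$ be its average over the fiber, which is a function of $\Lambda$. Bounds of the form $g\prec g'$ are understood simultaneously on the fiber. Put
\[
\#_z(B)=\#(L\cap B)-\#(L'\cap B).
\]

For $a\in\R^d$, let $B_a$ be the box with opposite vertices $0$ and $a$. For $k\in\Lambda^*$ define
\[
C_k(a)=\int_{\R^d/\Lambda}e\big(t\,\#((\Lambda+x)\cap B_a)+k\cdot x\big)\,dx .
\]
Its modulus depends only on the numbers $|a_r|$, and $|C_0(a)|^2=\fa{e(t\#_z(B))}$ for every translate $B$ of $B_a$.

An integral $\int\cdots da$ with no stated domain is taken over the set where $b\leq|a_r|\leq1/b$ for all $r$. Here $b$ is an arbitrary small constant. It may be smaller on the right side of an inequality than on the left.

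\subsection{Face Functions}
\begin{definition}
Let $S=I_1\times\cdots\times I_d$ be a box, $r$ a direction and $\xi\in\R$. The \textit{face function} is
\[
A_r^\xi(z,S)=\big\|\,u\mapsto e\big(t\,\#_z(S\cap\{p_r\leq u\})+\xi u\big)\big\|_{I_r}^2\ \in[0,1].
\]
We write $A_r=A_r^0$, and we call $|I_r|$ the \textit{thickness} of $S$.
\end{definition}

The face function is small when the phase oscillates as a face sweeps through $S$. Let $S_{u,u'}$ be $S$ with $I_r$ replaced by $(u,u']$. We agree that reversing an interval changes the sign of a count. Then
\begin{equation}\label{expand}
A_r^\xi(z,S)=\int e\big(t\,\#_z(S_{u,u'})+\xi(u'-u)\big)\,d\kappa_{I_r}(u,u'),
\end{equation}
and therefore
\begin{equation}\label{mean}
\fa{A_r(\cdot,S)}=\int\big|C_0\big(|I_1|,\dots,|u-u'|,\dots,|I_d|\big)\big|^2d\kappa_{I_r}(u,u').
\end{equation}

\begin{lemma}[Stability]\label{stab}
Move the points of $z$ without changing their $r$-th coordinates, and move the sides of $S$ other than $I_r$. If at most $Z$ points enter or leave $S$, then $A_r^\xi$ changes by a factor $O((1+Z)^2)$ in either direction.

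In particular, fix a thickness $M/V$ with $M\geq1$, and let the other sides be $O(1)$. Suppose that the sides, and all points lying in $S$ before or after the move, are displaced by $O(1/M)$. Then the factor is $\prec1$, simultaneously for all such $z,S,\xi$ and moves.
\end{lemma}
\begin{proof}
The function inside the norm is multiplied by a step function of modulus one with at most $Z$ jumps. Apply Lemma \ref{norm}. In the second statement, the points which enter or leave lie in $O(1)$ translates of fixed boxes of volume $O(1/V)$. Apply Lemma \ref{count}(1).
\end{proof}

\subsection{Splitting Lemma}
Choose thicknesses $\delta_r$ which tend to zero as $V\to\infty$. Let $S_r(a)$ be $B_a$ with its $r$-th side replaced by $(0,\delta_r]$. We abbreviate $A_r^\xi(z,S_r(a))$ to $A_r^\xi(z;a)$. This function does not depend on $a_r$.

\begin{lemma}[Splitting]\label{split}
\leavevmode
\begin{enumerate}
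\item We have
\[
\sup_k\int|C_k(a)|^2da\lesssim\int\big\langle\min\{1,(1+Z)^{2d}A_1\cdots A_d\}\big\rangle\,da .
\]
Here $Z$ counts the points of $z$ in $O(1)$ translates, depending on $a$, of fixed boxes of volume $O(\delta_i\delta_j)$ with $i\neq j$.
\item Let $\mathcal R$ be a set of directions with $V\delta_i\delta_j\lesssim1$ for distinct $i,j\in\mathcal R$. Simultaneously for all $k$ and all $a\in[b,1/b]^d$, with $L=\Lambda+x$,
\[
|C_k(a)|\prec\int\prod_{r\in\mathcal R}A_r^{-k_r}\big((L-a_r\be_r,L);a\big)^{1/2}dx .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On the left we may take all $a_r$ positive. For $u,u'\in\prod_r[0,\delta_r]$, let $B(u,u')=\prod_r(u_r,a_r+u_r']$. The number $|C_k(a+u'-u)|^2$ is the fiber average of $e(t\#_z(B(u,u'))+k\cdot(x-x'))$. It is nonnegative, so after enlarging the domain of $a$ we may average over $u$ and $u'$. Thus
\[
\int|C_k(a)|^2da\lesssim\int\Big\langle\Big|\avg_{u,u'}e\big(t\#_z(B(u,u'))\big)\Big|\Big\rangle da,
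\]
where the right integral is over positive $a$.

Expand the indicator of $B(u,u')$ using
\[
1_{(u_r,a_r+u_r']}=1_{(0,a_r]}-1_{(0,u_r]}+1_{(a_r,a_r+u_r']}.
\]
The term with no short interval is constant. Each term with one short interval depends on just one of the $2d$ variables. The other terms are supported in thin boxes along the codimension two faces of $B_a$. Let $Z$ be the number of points of $z$ in these boxes.

The coordinates of these points cut the range of each variable into at most $1+Z$ intervals. On a product of such intervals, the terms with several short intervals contribute a constant, so the integral factors. By Lemma \ref{norm}, the average over $u,u'$ is bounded by a constant times
\[
(1+Z)^{2d}\prod_r\big(A_r(z,S_r(a))+A_r(z,S_r(a)+a_r\be_r)\big).
\]
Each term of the expanded product selects a vertex of $B_a$. Translate that vertex to the origin. This preserves fiber averages and changes the signs of some $a_r$, which proves (1).

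(2) Let $u'=u$, with $u_r=0$ for $r\notin\mathcal R$. The substitution $x\mapsto x-u$ gives
\[
C_k(a)=\int e(k\cdot x)\avg_u e\big(t\,\#(L\cap(B_a+u))-k\cdot u\big)\,dx .
\]
Expand as before. The two terms which involve only $u_r$ add up to $\#_z(S_r(a)\cap\{p_r\leq u_r\})$, where $z=(L-a_r\be_r,L)$. Finally, $Z\prec1$ by Lemma \ref{count}(1).
\end{proof}

\subsection{Decoupling Lemma}
For $i\neq j$, let $u_{ij}(s)$ be the shear $p\mapsto p+sp_j\be_i$. Put $P_{ij}^Rg=\avg_{|s|\leq R}g\circ u_{ij}(s)$. The next proof is a version of the sector argument for $SL_2(\R)\ltimes\R^2$, see \cite[Chapter V]{HT}. It needs no smoothness of the functions.

\begin{lemma}\label{mix}
For real $g_1,g_2\in L^2(Y_V)$ and $RR'\geq2$,
\[
\big|\E[P_{ij}^Rg_1\cdot P_{ji}^{R'}g_2]-\E g_1\,\E g_2\big|\lesssim\frac{\log(RR')}{\sqrt{RR'}}\,\|g_1\|_2\|g_2\|_2 .
\]
\end{lemma}
\begin{proof}
We may assume that both means vanish. Choose a third index $l$. The maps $p\mapsto p+p_l(v_1\be_i+v_2\be_j)$ form a copy of $\R^2$ in $SL_d(\R)$. Let $\Pi$ be the projection-valued spectral measure of its action on $L_0^2(Y_V)$, with dual variable $(\xi_1,\xi_2)$.

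The action of $SL_d(\R)$ on $Y_V$ is ergodic, because every nontrivial character of $(\R^d/\Z^d)^2$ has an infinite $SL_d(\Z)$-orbit. By the Howe--Moore theorem \cite{HT}, a vector fixed by a noncompact closed subgroup is fixed by $SL_d(\R)$. Hence $\Pi(\{0\})=0$.

Conjugation by $u_{ij}(s)$ translates the slope $\xi_2/\xi_1$ by $s$, up to a fixed sign. Let $\Pi_\rho=\Pi(\{|\xi_2|\leq\rho|\xi_1|\})$. For $g$ in the range of $\Pi_\rho$, the functions $g\circ u_{ij}(s)$ and $g\circ u_{ij}(s')$ are therefore orthogonal when $|s-s'|>2\rho$. Since $P_{ij}^R$ is self-adjoint,
\[
\|\Pi_\rho P_{ij}^R\|^2=\|P_{ij}^R\Pi_\rho\|^2\leq\min\{1,2\rho/R\}.
\]
The same holds for $P_{ji}^{R'}$ with $\xi_1$ and $\xi_2$ exchanged. Letting $\rho\to0$ shows that the two axes contribute nothing to the inner product. Split the rest into the sets $2^m\leq|\xi_2/\xi_1|<2^{m+1}$. The total is at most $\|g_1\|_2\|g_2\|_2$ times
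\[
\sum_{m\in\Z}\min\{1,2^{m+2}/R\}^{1/2}\min\{1,2^{1-m}/R'\}^{1/2}\lesssim\frac{\log(RR')}{\sqrt{RR'}} .\qedhere
\]
\end{proof}

A function $g(z;a)\geq0$ is \textit{$(i,j,R)$-stable} if $g(z;a)\prec g(u_{ij}(s)z;a)$, simultaneously for all $a$ and all $|s|\leq R$.

\begin{lemma}[Decoupling]\label{dec}
Let $g_1(z;a)$ and $g_2(z;a)$ take values in $[0,1]$. Let $g_1$ be $(i,j,R)$-stable and $g_2$ be $(j,i,R')$-stable, with $2\leq RR'\leq V$. Suppose that for nonrandom $\mu,\nu,\mu'$,
\[
\int\fa{g_1}\,da\prec\mu,\qquad g_1\prec\nu,\qquad\E^*\fa{g_2}\prec\mu',
\]
the last two simultaneously in $a$. Then
\[
\int\fa{g_1g_2}\,da\prec\mu\mu'+\Big(\frac{\mu\mu'\nu}{RR'}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix $\epsilon>0$. Let $\cG$ be a likely event which realizes the three hypotheses with a factor $V^\epsilon$, and put $g_l'=1_\cG g_l$. By stability and \eqref{half}, there is a likely event $\cG'$ on which
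\[
g_1g_2\leq4V^{2\epsilon}\,P_{ij}^Rg_1'\cdot P_{ji}^{R'}g_2' .
\]
For every $a$ we have $\|g_2'\|_2^2\leq\E g_2'\lesssim V^\epsilon\mu'$. Also $\int\E g_1'\,da\leq V^\epsilon\mu$ and $\int\|g_1'\|_2^2\,da\leq V^{2\epsilon}\mu\nu$. Apply Lemma \ref{mix} for each $a$ and integrate. This bounds $\E[1_{\cG'}\int\fa{g_1g_2}da]$ by $O(V^{5\epsilon})$ times the stated quantity.
\end{proof}

\section{Proof of the Decay Theorem}
\subsection{Outline of the Proof}
We improve the exponent in the statement
\[
H(\gamma):\qquad Q:=\int_{[1,2]^d}|C_0(a)|^2da\prec V^{-\gamma}.
\]
The slab $S_r(a)$ contains about $M_r=V\delta_r$ points, so $H(\gamma)$ bounds the mean of $A_r$ by about $M_r^{-\gamma}$. If the face functions were independent, the Splitting Lemma would give $Q\prec(M_1\cdots M_d)^{-\gamma}$. Splitting only needs $M_iM_j\leq V$ for each pair. When $d\geq3$, the full product can exceed $V$, and the exponent grows.
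\begin{itemize}
\item[--] Base Case 1 shows that $\E Q\to0$.
\item[--] Base Case 2 gives $H(\gamma)$ for a small $\gamma>0$ depending on $K$.
\item[--] Induction I raises $\gamma$ to a value independent of $K$. This value exceeds $1$ if $d\geq5$.
\item[--] Induction II passes the exponent $1$ for $d=3,4$, after a small set of boxes $W$ is discarded.
\end{itemize}

\subsection{Base Case 1}
The number $\E|C_0(a)|^2$ depends only on $t$ and $v=V|B_a|$. Call it $p(v)$. Let $\bar p(v)$ be the average of $p$ over $[v,2v]$, and let $q(V)=\sup\{\bar p(v):v\geq V,\ t\in K\}$. For $a$ uniform in $[1,2]^d$, the product $a_1\cdots a_d$ has a bounded density, which is bounded below on $[2,4]$. Hence
\begin{equation}\label{pq}
\bar p(2V)\lesssim\E Q\lesssim q(V).
\end{equation}

\begin{lemma}\label{base1}
We have $q(V)\to0$ as $V\to\infty$.
\end{lemma}
\begin{proof}
Fix $t$, let $\Lambda\in X_1$ be irrational, and let $W=(0,1]^n$. The operators $T_sF=e(tN_s)\,F\circ\varphi_s$ form a unitary flow on $L^2(\R^d/\Lambda)$, and $\psi_s(0,t)=\int T_s1$. Suppose this flow has an eigenfunction $F$. By ergodicity we may take $|F|=1$, and then
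\begin{equation}\label{eigen}
\sup_s\big\|e(tN_s(\cdot+\be_1/j))-e(tN_s)\big\|_2\leq2\|F(\cdot+\be_1/j)-F\|_2\to0\quad\text{as }j\to\infty.
\end{equation}

Fix a small $v>0$ and take $s=vj$. The difference $N_s(x+\be_1/j)-N_s(x)$ is a signed count of the points of $\Lambda+x$ in two slabs of total volume $2v$. Let $Z(x)$ be the unsigned count. Then $\int Z=2v$, and Siegel's formula gives $\E\int Z(Z-1)=4v^2$. So, with probability at least $1-4v$,
\[
|\{x:Z(x)=1\}|\geq\int Z-\int Z(Z-1)\geq v .
\]
With probability at least $1-4v$ this holds for infinitely many $j$, which contradicts \eqref{eigen} because $e(t)\neq1$. As $v$ is arbitrary, almost surely there is no eigenfunction.

By Wiener's lemma and bounded convergence, the quantity
\[
F_\ell(t)=\avg_{u,u'\in[0,\ell]}p(|u-u'|)=\E\Big|\avg_{u\in[0,\ell]}e\big(t\#_z(W\times(0,u])\big)\Big|^2
\]
tends to zero as $\ell\to\infty$. It is continuous in $t$, and $F_{2\ell}\leq F_\ell$ by convexity and translation invariance. By Dini's theorem, the convergence along powers of two is uniform on $K$. Finally, $\bar p(v)\lesssim F_\ell$ when $4v\leq\ell\leq8v$.
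\end{proof}

\subsection{Base Case 2}
\begin{lemma}\label{base2}
The statement $H(\gamma)$ holds for some $\gamma>0$.
\end{lemma}
\begin{proof}
Take $\alpha=1/2$, $\delta_1=V^{-1/3}$ and $\delta_r=V^{-3/4}$ for $r\geq2$. A fixed set of volume $v$ contains a point of $z$ with probability at most $2Vv$. So Lemma \ref{split}(1) gives
\[
\E Q\lesssim\int\E[A_1A_2A_3]\,da+V^{-1/12}.
\]

Put $R=V^{-3/8}$ and $R'=V^{11/24}$. For $|s|\leq R$, the shear $u_{21}(s)$ changes $A_1A_3$ with probability $O(VR\delta_1^2+VR\delta_3)$. For $|s|\leq R'$, the shear $u_{12}(s)$ changes $A_2$ with probability $O(VR'\delta_2^2)$. Both probabilities are $O(V^{-1/24})$, and $RR'=V^{1/12}$. By Lemma \ref{mix},
\[
\E[A_1A_2A_3]=\E[A_1A_3]\,\E A_2+O(V^{-1/25}).
\]
In the same way $\E[A_1A_3]=\E A_1\,\E A_3+O(V^{-1/25})$.

By \eqref{mean}, $\E A_r\lesssim\sum_{j\geq1}2^{-j/2}\bar p(2^{-j}V|S_r(a)|)$. Cut this sum at $2^j=V^{1/25}$ and use \eqref{pq}. We get a constant $C$ such that, for large $V$,
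\[
q(V)\leq Cq(V^{3/5})q(V^{1/5})^2+CV^{-1/50}.
\]

Choose $c_0>0$ with $Cc_0^2\leq1/2$. By Lemma \ref{base1}, we can choose a large $V_1$ with $q(V_1^{1/5})\leq c_0/2$ and $CV_1^{-1/100}\leq c_0/2$. Choose $0<\gamma\leq1/100$ with $V_1^\gamma\leq2$. Then $q(V)\leq c_0V^{-\gamma}$ on $[V_1^{1/5},V_1]$. The recursion extends this bound to all larger $V$. Hence $\E Q\lesssim V^{-\gamma}$.
\end{proof}

\subsection{Induction I}
We first record what $H(\gamma)$ says about face functions.

\begin{lemma}\label{cons}
Suppose $H(\gamma)$ holds and $\gamma<1-\alpha$.
\begin{enumerate}
\item Let $\ell_1,\dots,\ell_d\lesssim1$. Let $S$ have thickness $\ell_r$, and let its other sides be independent and uniform in the intervals $(0,\ell_j]$. Then $\avg_S\fa{A_r(\cdot,S)}\prec(V\ell_1\cdots\ell_d)^{-\gamma}$.
\item We have $\E^*\fa{A_r(\cdot,S)}\prec(V|S|)^{-\gamma}$, simultaneously for all $S$ with sides $O(1)$.
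\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\epsilon>0$. Let $\cG$ be the event that
\[
\avg_{a\in\prod_j[\ell_j,2\ell_j]}|C_0(a)|^2\leq V^\epsilon(V\ell_1\cdots\ell_d)^{-\gamma}
\]
whenever all $\ell_j\leq V$ are integer powers of two. This is automatic if $V'=V\ell_1\cdots\ell_d$ is at most $V^\epsilon$. There are $O(\log^dV)$ other cases. After a diagonal rescaling, each is an instance of $H(\gamma)$ on $X_{V'}$, with $V^\epsilon\leq V'\leq V^{d+1}$. So $\cG$ is likely.

On $\cG$, decompose all side lengths in \eqref{mean} dyadically. The resulting geometric series converge because $\gamma<1-\alpha$. This proves (1), with the bound $O(V^\epsilon(V\ell_1\cdots\ell_d)^{-\gamma})$. The same bound holds whenever $D^{-1}\Lambda\in\cG$ for some diagonal $D\in SL_d(\R)$ with entries in $[2^{-n},2]$.

For (2), let the entries $D_j$ with $j\neq r$ be independent and uniform in $[1,2]$. By invariance,
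\[
\E\big[1_\cG\fa{A_r(\cdot,S)}\big]=\E\avg_D\big[1_\cG(D^{-1}\Lambda)\fa{A_r(\cdot,DS)}\big].
\]
By \eqref{mean}, $\avg_D\fa{A_r(\cdot,DS)}$ is at most a constant times the average in (1), where $\ell_r$ is the thickness of $S$ and the other $\ell_j$ are twice its sides. The previous paragraph now gives (2).
\end{proof}

Let $\gamma_*=7/9$ if $d=3$, let $\gamma_*=15/16$ if $d=4$, and let $\gamma_*=1$ if $d\geq5$. Define $m_2,\dots,m_d$ and $\theta$ by
\begin{equation}\label{mi}
2(1-m_i)=\gamma_*(m_2+\cdots+m_{i-1}+nm_i),\qquad\theta=\frac{2+m_2+\cdots+m_d}3 .
\end{equation}
Section \ref{data} shows that $0<m_i<1$ and $\theta>1$.

\begin{lemma}[Induction I]\label{ind1}
Suppose $H(\gamma)$ holds, with $0<\gamma\leq\gamma_*$ and $\gamma<1$. Then
\[
\sup_k\int|C_k(a)|^2da\prec V^{-\theta\gamma}.
\]
In particular $H(\theta\gamma)$ holds.
\end{lemma}
\begin{proof}
Take $\alpha<1-\gamma$. Put $M_1=V^{2/3}$, $M_i=V^{m_i/3}$ for $i\geq2$, and $\delta_r=M_r/V$. Then $V\delta_i\delta_j\leq1$ for $i\neq j$, so $Z\prec1$ in Lemma \ref{split}(1). Since $M_1\cdots M_d=V^\theta$, it is enough to prove
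\begin{equation}\label{claim}
\int\fa{A_1\cdots A_i}\,da\prec\mu_i:=(M_1\cdots M_i)^{-\gamma}
\end{equation}
for $1\leq i\leq d$. The case $i=1$ follows from Lemma \ref{cons}(1). Let $i\geq2$ and assume \eqref{claim} for $i-1$. Put $g=A_1\cdots A_{i-1}$.

\medskip
\noindent\textit{Step 1: local averaging.} We average $g$ over moves which hardly affect $A_i$. Let $J=\{2,\dots,d\}\setminus\{i\}$ and $\rho=1/M_i$. Choose $y,y'$ uniformly in $[0,\rho]^J$, viewed as vectors of $\R^d$. Choose $w,w'$ uniformly in
\[
D=\{p:\ |p_1|\leq\delta_1,\ p_i=0,\ |p_j|\leq\rho\text{ for }j\in J\}.
\]
All choices are independent. Define
\[
\bar g(z;a)=\avg_{a_i}\ \avg_{y,y',w,w'}g\big((L+w-y,\,L'+w'-y);\ a+y'-y\big).
\]
Since $\delta_1\leq\rho$, these moves change $A_i$ by a factor $\prec1$, by Lemma \ref{stab}. They preserve the measure on the fiber and the measure $da$. Also $A_i$ does not depend on $a_i$. Hence
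\[
\int\fa{gA_i}\,da\prec\int\fa{\bar gA_i}\,da,\qquad\int\fa{\bar g}\,da\prec\mu_{i-1}.
\]

\medskip
\noindent\textit{Step 2: stability.} Let $R=V^{-1/3}$ and $R'=V/M_i^2$. For $|s|\leq R$, the shear $u_{i1}(s)$ changes only the $i$-th coordinates of the points of $z$. The points counted by the factor $A_1$ in $\bar g$ have $|p_1|\leq2\delta_1$, so they move by $O(R\delta_1)=O(1/M_1)$. The points counted by $A_j$, for $1<j<i$, have $|p_1|\lesssim1$, so they move by $O(R)=O(1/M_j)$. Thus $\bar g$ is $(i,1,R)$-stable. Similarly $A_i$ is $(1,i,R')$-stable, because $R'\delta_i=1/M_i$.

\medskip
\noindent\textit{Step 3: a pointwise bound.} We show that, simultaneously in $a$,
\begin{equation}\label{sup}
\bar g\prec\nu:=(M_1\rho^{d-2})^{-\gamma}.
\end{equation}
Use $g\leq A_1$. In the definition of $\bar g$, this factor equals $A_1((L+w,L'+w'),S)$, where for $j\in J$ the $j$-th side of $S$ has endpoints $y_j$ and $a_j+y_j'$.

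As a function of these two endpoints $v,v'$, the integrand in \eqref{expand} has the form $G(v')\overline{G(v)}$. So $A_1$ is a positive semidefinite kernel in $(v,v')$. By Cauchy--Schwarz, its average over $[0,\rho]\times(a_j+[0,\rho])$ is at most the mean of its averages over $[0,\rho]^2$ and $(a_j+[0,\rho])^2$. Apply this for each $j\in J$ in turn, as in the proof of Gowers's box norm inequality. Since $A_1\geq0$, we obtain
\[
\bar g\lesssim\sup_{L,L'}\ \avg_{w,w'\in D}F(L+w,L'+w'),\qquad F(z)=\avg_{a_i}\ \avg_{|a_j|\leq\rho\ (j\in J)}A_1(z;a).
\]
The supremum is over the fiber above $\Lambda$.

Put $\rho'=1/(M_1\rho^{d-2})$. Translate $L$ and $L'$ along $\be_i$ by at most $\rho'$. The points which enter or leave a slab occurring in $F$ lie in $O(1)$ translates of a fixed box of volume $\delta_1\rho^{d-2}\rho'=1/V$. So $F$ changes by a factor $\prec1$, by Lemmas \ref{stab} and \ref{count}(1). We may therefore replace $D$ by $D+[0,\rho']\be_i$, which has volume at least $1/V$. Two applications of Lemma \ref{count}(2) give $\bar g\prec\fa F$. Lemma \ref{cons}(1) gives $\fa F\prec\nu$, which proves \eqref{sup}.

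\medskip
\noindent\textit{Step 4: decoupling.} By Lemma \ref{cons}(2), $\E^*\fa{A_i}\prec M_i^{-\gamma}$ simultaneously in $a$. So Lemma \ref{dec} gives
\[
\int\fa{\bar gA_i}\,da\prec\mu_i+\Big(\frac{\mu_i\nu}{RR'}\Big)^{1/2}.
\]
By \eqref{mi} and $\gamma\leq\gamma_*$,
\[
\nu/\mu_i=(M_2\cdots M_{i-1}M_i^{\,n})^\gamma\leq V^{2(1-m_i)/3}=RR'.
\]
Thus the second term is at most $\mu_i$, and \eqref{claim} follows.
\end{proof}

Start from Lemma \ref{base2} and apply Induction I finitely many times. For $d=3,4$ we get $H(\gamma_*)$. For $d\geq5$ we get $H(\gamma)$ for every $\gamma<1$. One more application, with $1/\theta<\gamma<1$, then gives an exponent above $1$.

\subsection{Induction II}
In this section $d$ is $3$ or $4$. Put $\tau=2n/d>1$. Let $S$ have thickness $\delta\geq1/V$ in direction $r$, and define $\rho$ by $V\rho=(V\delta)^\tau$. For a translate $L$ of $\Lambda$, let
\[
U_r(L,S)=\avg_{y,y'\in[0,\rho]}A_r\big((L-y\be_r,\,L-y'\be_r),S\big).
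\]
By \eqref{expand}, this equals $\int|h_L|^2d\kappa_{I_r}$, where $h_L(u,u')=\avg_ye(t\,\#((L-y\be_r)\cap S_{u,u'}))$. For all $L,L'$ and $\xi$, the bound $|h_Lh_{L'}|\leq|h_L|^2+|h_{L'}|^2$ therefore gives
\begin{equation}\label{U}
\avg_{y,y'\in[0,\rho]}A_r^\xi\big((L-y\be_r,\,L'-y'\be_r),S\big)\leq U_r(L,S)+U_r(L',S).
\end{equation}

In $U_r$, the relative position of the two lattices runs only over a segment. Shearing sweeps this segment through a cone, and $\tau$ is chosen so that the cone is as large as the torus.

\begin{lemma}[Cone]\label{cone}
Let $0\leq\gamma<1-\alpha$ and $1/V\leq\delta\leq1$. Fix a family of cross-sections perpendicular to $\be_r$, with sides $O(1)$. Suppose $\E^*\fa{A_r(\cdot,S')}\prec(V\delta')^{-\gamma}$, simultaneously for all boxes $S'$ with such a cross-section and thickness $\delta'\leq\delta$. Then $\E^*\fa{U_r(\cdot,S)}\prec(V\delta)^{-\gamma}$, simultaneously for all $S$ with such a cross-section and thickness $\delta$.
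\end{lemma}
\begin{proof}
Let $\Phi(\Lambda,S;w)=\int A_r((\Lambda+x,\Lambda+x+w),S)\,dx$. This is nonnegative and unchanged by translating $S$. It is $\Lambda$-periodic in $w$, with mean $\fa{A_r(\cdot,S)}$. Also $\fa{U_r}\leq2\avg_{|y|\leq\rho}\Phi(\Lambda,S;y\be_r)$.

Consider the integers $j\geq0$ with $M_j:=2^{-j}V\delta\geq1$. Let $S^j$ be $S$ with its $r$-th side replaced by $(0,2^{-j}\delta]$. Cut $I_r$ into $2^j$ equal intervals $I'$. Since $\|1_{I'}h\|_{I_r}^2=2^{-j(2-\alpha)}\|h\|_{I'}^2$, the triangle inequality gives $\Phi(\Lambda,S;w)\leq2^{j\alpha}\Phi(\Lambda,S^j;w)$. With $\rho_j=2^{-\tau j}\rho$, it follows that
\begin{equation}\label{Zj}
\fa{U_r}\lesssim\frac1{V\delta}+\sum_j2^{(\alpha-\tau)j}\Psi_j,\qquad\Psi_j(\Lambda)=\avg_{\rho_{j+1}\leq|y|\leq\rho_j}\Phi(\Lambda,S^j;y\be_r).
\end{equation}

Fix $j$. Let $g_s(p)=p+p_rs$, where $s$ is uniform in the cube $\{s_r=0,\ \|s\|_\infty\leq V/M_j^2\}$. This shear moves the points of $S^j$ by $O(1/M_j)$. By Lemma \ref{stab},
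\[
\Phi(g_s\Lambda,S^j;y\be_r)\prec\Phi\big(\Lambda,S^j;y(\be_r-s)\big).
\]
As $y$ and $s$ vary, the law of $y(\be_r-s)$ is at most a constant times the uniform law on a box. The volume of that box is comparable to
\[
\rho_j\big(\rho_jV/M_j^2\big)^n=M_j^{\tau d-2n}/V=1/V .
\]
So Lemma \ref{count}(2) gives $\avg_s\Psi_j(g_s\Lambda)\prec\fa{A_r(\cdot,S^j)}$, simultaneously for all cross-sections.

Fix $\epsilon>0$. Let $\cG$ be a likely event which realizes these $O(\log V)$ bounds, and the hypothesis, with a factor $V^\epsilon$. Let $\cG'$ be the event that, for each $j$, we have $g_s^{-1}\Lambda\in\cG$ for at least half of all $s$. It is likely by \eqref{half}. By invariance,
\[
\E[1_{\cG'}\Psi_j]\leq2\,\E\big[1_\cG\avg_s\Psi_j(g_s\Lambda)\big]\lesssim V^{2\epsilon}2^{j\gamma}(V\delta)^{-\gamma}.
\]
Insert this in \eqref{Zj}. The sum converges because $\alpha+\gamma<\tau$.
\end{proof}

The second induction concerns the statement
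\[
H'(\eta):\qquad\int_1^2|C_0(1,\dots,1,a_d)|^2da_d\prec V^{-\eta},
\]
which is trivial for $\eta=0$. Put $\beta=1/(1+\tau+\gamma_*)$ and write $a'=(a_1,\dots,a_n)$.

\begin{lemma}[Induction II]\label{ind2}
Suppose $H'(\eta)$ holds with $0\leq\eta<1$, and let
\[
\eta'=2\beta\gamma_*+(1-\beta)\eta/\tau .
\]
For every $\epsilon>0$ there is a likely set $\cE\subset X_V\times[1,2]^n$ such that, for all $\Lambda$ and all $k\in\Lambda^*$,
\[
\int1_\cE(\Lambda,a')\,|C_k(a)|^2da\leq V^{\epsilon-\eta'} .
\]
Moreover, $H'(\eta')$ holds.
\end{lemma}
\begin{proof}
Take $\alpha<1-\max\{\gamma_*,\eta\}$ and $M=V^\beta$. Let $\delta_1=\delta_2=M/V$ and $V\delta_d=(V/M)^{1/\tau}$. The corresponding lengths in the definition of $U_r$ are
\[
\rho_1=\rho_2=M^{-1-\gamma_*},\qquad\rho_d=1/M .
\]
Write $U_r(L;a)=U_r(L,S_r(a))$. Since $\beta<1/2$ and $\delta_d\leq1/M$, Lemma \ref{split}(2) applies with $\mathcal R=\{1,2,d\}$. Together with Cauchy--Schwarz, it gives $|C_k(a)|^2\prec G_k(a)F_k(a)$ for positive $a$, where
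\begin{align*}
G_k(a)&=\int\prod_{r=1,2}A_r^{-k_r}\big((L-a_r\be_r,L);a\big)\,dx,\\
F_k(a)&=\int A_d^{-k_d}\big((L-a_d\be_d,L);a\big)\,dx .
\end{align*}
All the bounds below are simultaneous in $k$.

Replace $a_d$ by $a_d+y'-y$, with $y,y'\in[0,\rho_d]$. This changes $G_k$ by a factor $\prec1$, by Lemma \ref{stab}. By \eqref{U} and translation invariance, the average of $F_k$ over $y,y'$ is at most $2\fa{U_d(\cdot;a)}$, which does not depend on $a_d$. Thus, simultaneously in $a'$,
\begin{equation}\label{GF}
\int|C_k(a)|^2da_d\prec\fa{U_d(\cdot;a)}\int_{a_d>0}G_k(a)\,da_d .
\end{equation}

Fix $a'\in[1,2]^n$. Rescale $H'(\eta)$ and decompose the thickness dyadically, as in Lemma \ref{cons}. This gives $\fa{A_d(\cdot,S')}\prec(V\delta')^{-\eta}$, simultaneously for all thicknesses $\delta'\leq1$, when $S'$ has the cross-section determined by $a'$. The Cone Lemma, applied to this one cross-section, gives
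\begin{equation}\label{Ud}
\fa{U_d(\cdot;a)}\prec V^{-(1-\beta)\eta/\tau}.
\end{equation}
The probability of failure is bounded uniformly in $a'$. So \eqref{Ud} holds on $X_V\times[1,2]^n$.

Next we integrate $G_k$. Replace $L$ by $L-y$ and $a$ by $a+y'-y$, where now $y,y'\in[0,\rho_1]\be_1+[0,\rho_2]\be_2$. Since $\rho_1\leq1/M$, the variables $y_2,y_2'$ change the first factor of $G_k$ by a factor $\prec1$. The same is true of $y_1,y_1'$ and the second factor. Averaging and using \eqref{U}, we get
\[
\int_{a>0}G_k\,da\prec\int_{a>0}\int\prod_{r=1,2}\big(U_r(L;a)+U_r(L-a_r\be_r;a)\big)\,dx\,da\lesssim\int\fa{U_1U_2}\,da .
\]
The last step translates a vertex to the origin, as in Lemma \ref{split}.

The points of $L$ counted by $U_1$ have $|p_1|\lesssim\rho_1$. So $U_1$ is $(2,1,M^{\gamma_*})$-stable, and likewise $U_2$ is $(1,2,M^{\gamma_*})$-stable. By $H(\gamma_*)$, Lemma \ref{cons}(2) and the Cone Lemma, $\E^*\fa{U_r}\prec M^{-\gamma_*}$ for $r=1,2$, simultaneously in $a$. In particular $\int\fa{U_1}da\prec M^{-\gamma_*}$. Lemma \ref{dec} with $\nu=1$ now gives
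\begin{equation}\label{G}
\sup_k\int_{a>0}G_k\,da\prec M^{-2\gamma_*}=V^{-2\beta\gamma_*}.
\end{equation}
Let $\cE$ be the set on which \eqref{GF}, \eqref{Ud} and \eqref{G} hold with a factor $V^{\epsilon/3}$. This proves the first assertion.

By Markov's inequality, $\int|C_0(a)|^2da_d\leq V^{2\epsilon-\eta'}$ on a likely set of pairs $(\Lambda,a')$. By Fubini, for each $V$ and $t$ some $a'$ has no larger probability of failure. Rescale this $a'$ to $(1,\dots,1)$ by a diagonal matrix of determinant one. If $b\leq2^{-n}$, the new range of $a_d$ contains $[1,2]$. This proves $H'(\eta')$.
\end{proof}

Section \ref{data} shows that $\eta'\geq\eta+1/112$ for $0\leq\eta\leq1$. So $H'(\eta)$ holds for every $\eta<1$. A last application, with $\eta$ close to $1$, has $\eta'>1$.

\subsection{Proof of Theorem \ref{decay}}
Let $\Omega=X_1\times[1,2]^n$, where $a'$ stands for the box $W=\prod_{r\leq n}(0,a_r]$. Dividing the last coordinate by $V$ identifies $X_1$ with $X_V$, and $\psi_{Va_d}(k,t)$ with $C_k(a)$. The two inductions therefore give the following, for every $d\geq3$. There are $c>0$, depending only on $d$, and sets $\cE_{V,t}\subset\Omega$ of measure $1-O(V^{-\delta})$, such that for all $\Lambda$ and $k$,
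\[
\int_{[1,2]^n}1_{\cE_{V,t}}\int_V^{2V}|\psi_s(k,t)|^2ds\,da'\leq V^{-4c}.
\]
Here $\delta>0$ depends on $K$, and we may take $\delta\leq c$.

We now remove the dependence on $t$. Choose a $V^{-\delta/2}$-dense set $K_V\subset K$ with $O(V^{\delta/2})$ elements, symmetric under $t\mapsto1-t$. Let $\cE_V$ be the intersection of the sets $\cE_{V,t}$, $t\in K_V$, with the event $\Delta\leq V^{\delta/10}$ from Lemma \ref{disc}. It is likely.

On $\cE_V$ and for $V\leq s\leq2V$, the function $F(t)=|\psi_s(k,t)|^2+|\psi_s(k,-t)|^2$ is a polynomial in $\cos2\pi t$ of degree at most $2\Delta$. Markov's inequality for polynomials says that $\|P'\|_\infty\leq(\deg P)^2\|P\|_\infty$ on $[-1,1]$. After rescaling it gives $\sup_K|F'|\lesssim V^{\delta/5}\sup_KF$. So $\sup_KF\leq2\max_{K_V}F$ for large $V$. Summing over $K_V$, we get for all $\Lambda$ and $k$
\begin{equation}\label{final}
\int_{[1,2]^n}1_{\cE_V}\int_V^{2V}(1+s)^c\sup_{t\in K}|\psi_s(k,t)|^2ds\,da'\lesssim V^{-2c}.
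\end{equation}

By Borel--Cantelli, almost every point of $\Omega$ lies in $\cE_V$ for all large powers of two $V$. Summing \eqref{final} shows that, almost everywhere on $\Omega$, all the numbers $\Sigma_K(k)$ are finite. Let $K$ exhaust $(0,1)$. By Fubini, the theorem holds for at least one box. Diagonal matrices of determinant one and translations carry it to every box. \qed

\begin{corollary}\label{offdiag}
Let $l_j(\Lambda)\in\Lambda^*$ be measurable, with $|l_j|\to\infty$ almost surely. Then $\Sigma_K(l_j)\to0$ in probability on $\Omega$.
\end{corollary}
\begin{proof}
The bound \eqref{final} is uniform in $k$. So the part of $\Sigma_K(l_j)$ with $s\geq V$ tends to zero in probability as $V\to\infty$, uniformly in $j$. For fixed $s$, the function $N_s$ takes finitely many values. Hence $\sup_t|\psi_s(l_j,t)|\to0$ by the Riemann--Lebesgue lemma. The part with $s\leq V$ then tends to zero by bounded convergence.
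\end{proof}

\section{The Spectrum of $f_{\Lambda,W}$}
Fix a point of $\Omega$ at which $\Lambda$ is irrational, all $\Sigma_K(k)$ are finite, and
\begin{equation}\label{dev}
\sup_x\big|N_s(x)-|W|s\big|\lesssim(1+|s|)^{c/4}.
\end{equation}
Almost every point qualifies, by Section 4, Lemma \ref{disc} and Borel--Cantelli. In this section constants may depend on the point. Write $f=f_{\Lambda,W}$.

\subsection{Spectral Densities}
For $k\in\Lambda^*$ define a function on $W$ by
\[
h_k(w)=\int_0^{r(w)}e\big(k\cdot\varphi_s(w,0)\big)\,ds .
\]
Integration along return segments is a bounded map of $L^2(\R^d/\Lambda)$ onto $L^2(W)$. So the $h_k$ span a dense subspace of $L^2(W)$. Their spectral measures $\sigma_{k,k'}$ on $\R/\Z$ are defined by
\[
\int e(-mt)\,d\sigma_{k,k'}(t)=\int_Wh_k(f^mw)\overline{h_{k'}(w)}\,dw .
\]

\begin{lemma}\label{density}
For $l\in\Lambda^*$ and $\xi\in\R$, the limit along powers of two
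\[
\Theta_{l,\xi}(t)=\lim_{V\to\infty}\int_{-V}^Ve(-\xi s)\,\psi_s(l,t)\,ds
\]
exists in $L^2_{\rm loc}(0,1)$, uniformly in $\xi$. It has the following properties.
\begin{enumerate}
\item If $\Sigma_K(l_j)\to0$ for every $K$, then $\Theta_{l_j,\xi}\to0$ in $L^2_{\rm loc}(0,1)$, uniformly in $\xi$.
\item On $(0,1)$ we have $d\sigma_{k,k'}=\Theta_{k-k',k_d}(t)\,dt$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi$ be smooth and supported in $K$. The $m$-th Fourier coefficient of $\chi\,\psi_s(l,\cdot)$ is
\[
G_s(m)=\int\hat\chi(m-N_s(x))\,e(l\cdot x)\,dx .
\]
Consider a block $V\leq|s|\leq2V$. By \eqref{dev} and the rapid decay of $\hat\chi$, the pairs $(s,m)$ with $|m-|W|s|\geq V^{c/2}$ contribute $O(1/V)$ to the $\ell^2$ norm of $\int e(-\xi s)G_s\,ds$. For each $m$, the remaining $s$ form a set of measure $O(V^{c/2})$. Apply Cauchy--Schwarz in $s$, then Parseval, and note that $|\psi_{-s}(l,t)|=|\psi_s(l,-t)|$. We obtain
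\[
\Big\|\chi\int_{V\leq|s|\leq2V}e(-\xi s)\psi_s(l,\cdot)\,ds\Big\|_2\lesssim V^{-c/4}\Sigma_K(l)^{1/2}+V^{-1}.
\]
This proves convergence. Estimating the part $|s|\leq V$ directly gives $\|\chi\Theta_{l,\xi}\|_2\lesssim(V\Sigma_K(l))^{1/2}+V^{-1}$ for every large power of two $V$. This proves (1).

The torus is the disjoint union of the return segments. If $x$ lies on the segment of $w$, then $\varphi_s(x)$ lies on the segment of $f^mw$ exactly when $N_s(x)=m$. Hence
\[
\int e(-mt)\,d\sigma_{k,k'}=\int_\R e(-k_ds)\int1_{\{N_s=m\}}(x)\,e((k-k')\cdot x)\,dx\,ds .
\]
Convolve in $m$ with $\hat\chi$. The $m$-th Fourier coefficient of $\chi\sigma_{k,k'}$ is then the absolutely convergent integral $\int e(-k_ds)G_s(m)\,ds$, with $l=k-k'$. This is also the $m$-th Fourier coefficient of $\chi\Theta_{l,k_d}$, which proves (2).
\end{proof}

\begin{lemma}\label{pos}
For almost every $t\in(0,1)$ there is $k\in\Lambda^*$ with $\Theta_{0,k_d}(t)>0$.
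\end{lemma}
\begin{proof}
Each $\Theta_{0,k_d}$ is nonnegative, being the density of $\sigma_{k,k}$. Suppose they all vanish on a compact set $E\subset(0,1)$ of positive measure. By uniform convergence, $\xi\mapsto\Theta_{0,\xi}$ is a bounded continuous map into $L^2(E)$. The numbers $k_d$ are dense in $\R$, so this map is zero. Integrating against a Gaussian in $\xi$ gives, for each $\epsilon>0$,
\[
\int_\R\exp(-s^2/\epsilon^2)\,\psi_s(0,t)\,ds=0\quad\text{for almost every }t\in E .
\]
This is impossible for small $\epsilon$, because $|\psi_s(0,t)-1|\leq2|W||s|$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{density}(2), the maximal spectral type of $f$ is absolutely continuous on $(0,1)$. On $L^2_0(W)$ it has no atom at $0$, since $f$ is ergodic. By Lemma \ref{pos}, it is equivalent to Lebesgue measure.

It remains to find the multiplicity. Choose measurably $l_j\in\Lambda^*$ with last coordinate in $(0,1/j)$. Then $|l_j|\to\infty$. By Corollary \ref{offdiag} and a diagonal argument, we may pass to a subsequence such that, almost everywhere on $\Omega$, we have $\Sigma_K(il_j)\to0$ for every nonzero integer $i$ and every $K$. Assume that our fixed point has this property too.

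Fix $k\in\Lambda^*$ and $N\geq1$. Let $\Gamma_j(t)$ be the $N\times N$ matrix of spectral densities of the functions $h_{k+l_j},h_{k+2l_j},\dots,h_{k+Nl_j}$. In the spectral representation, $\Gamma_j(t)$ is the Gram matrix of $N$ vectors in the fiber over $t$. So its rank is at most the multiplicity at $t$, for almost every $t$.

The off-diagonal entries of $\Gamma_j$ tend to zero in $L^2_{\rm loc}$, by Lemma \ref{density}(1). The diagonal entries tend to $\Theta_{0,k_d}$, by continuity in $\xi$. Along a subsequence the convergence holds almost everywhere. Hence the multiplicity is at least $N$ almost everywhere on $\{\Theta_{0,k_d}>0\}$. Since $k$ and $N$ are arbitrary, Lemma \ref{pos} shows that it is infinite almost everywhere.

This proves the theorem almost everywhere on $\Omega$. As before, Fubini and a diagonal rescaling give it for every box. \qed

\subsection{Proof of Corollary \ref{rot}}
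For $A\in GL_n(\R)$ and $\omega,\zeta\in\R^n$, consider the unimodular lattice
\[
\Lambda=\big\{\big(v,\ |\det A|\,(j+\zeta\cdot v)\big):\ v=A^{-1}(m+j\omega),\ (m,j)\in\Z^n\times\Z\big\}.
\]
By the block $LU$ decomposition, $(A,\omega,\zeta)$ are smooth coordinates on an open set of matrices of determinant $\pm1$. So Theorem \ref{main}, with $W=(0,1]^n$, applies for almost every $(A,\omega,\zeta)$.

Suppose that $P$ injects into the torus and $\|\zeta\|_1<1$. Fix $w\in W$. Distinct lattice vectors with $w+v\in W$ have distinct $j$, and their values of $\zeta\cdot v$ differ by less than $1$. So they are ordered by $j$ exactly as by their last coordinate. Thus $A$ conjugates $f_{\Lambda,W}$ to the first return map of the rotation to $P$. The corollary follows by Fubini. \qed

\section{The Numerical Data}\label{data}
\subsection{Exponents for Induction I}
Put $s_1=0$ and $s_i=m_2+\cdots+m_i$. From \eqref{mi},
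\[
m_i=\frac{2-\gamma_*s_{i-1}}{2+n\gamma_*},\qquad2-\gamma_*s_i=2\Big(1-\frac{\gamma_*}{2+n\gamma_*}\Big)^{i-1}.
\]
Hence $0<m_i<1$. The condition $\theta>1$ means $s_d>1$, which is equivalent to
\[
\Big(1-\frac{\gamma_*}{2+n\gamma_*}\Big)^n<1-\frac{\gamma_*}2 .
\]
The table verifies this in every dimension.
\[
\begin{array}{c|c|l|l}
n&\gamma_*&\text{left side}&\text{right side}\\ \hline
2&7/9&(25/32)^2=0.6103\ldots&11/18=0.6111\ldots\\
3&15/16&(62/77)^3=0.5220\ldots&17/32=0.53125\\
4&1&(5/6)^4=0.4822\ldots&1/2\\
\geq5&1&\leq\exp(-5/7)=0.4895\ldots&1/2
\end{array}
\]

\subsection{Exponents for Induction II}
The values are as follows.
\[
\begin{array}{c|c|c|c|c}
n&\gamma_*&\tau&\beta&\eta'\\ \hline
2&7/9&4/3&9/28&(56+57\eta)/112\\
3&15/16&3/2&16/55&(30+26\eta)/55
\end{array}
\]
In both rows $\eta'-\eta$ is decreasing in $\eta$. At $\eta=1$ it equals $1/112$ and $1/55$ respectively.

\end{document}
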